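\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\RP{\mathbb{RP}}
\def\CC{\mathcal C}
\def\sm{\mathrm{sm}}
\def\tp{\mathrm{top}}

\title{A Light Bulb Theorem for the Genus of Knot Cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the free homotopy classes, in an arbitrary closed oriented $3$-manifold $Y$, in which any two knots cobound a surface of uniformly bounded genus in $Y\times I$. They are exactly the classes having algebraic intersection number one with a $2$-sphere. The answer is the same in the smooth and topological categories, and for $Y\neq S^3$ it is the same modulo local knots. Every finite value of the optimal bound occurs. We also show that a knot meeting a projective plane once absorbs every strongly negative amphichiral knot up to smooth concordance.
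\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Throughout, $Y$ is a closed, connected, oriented $3$-manifold, $\pi=\pi_1(Y)$, and $I=[0,1]$. Knots are oriented. A \emph{cobordism} from $K$ to $K'$ is a compact, connected, oriented, properly embedded surface in $Y\times I$ with boundary $K\times\{0\}\cup(-K')\times\{1\}$. For freely homotopic knots, let $d^{\sm}(K,K')$ and $d^{\tp}(K,K')$ be the least genus of a smooth, respectively locally flat, cobordism. In either category put
$$\dot d(K,K')=\min\{\,d(K\#J,K'\#J')\mid J,J'\subset S^3\,\}.$$
Passing from $d$ to $\dot d$ amounts to allowing singular points which are cones on knots. For a free homotopy class $x$, the function $d$ is a metric on the set $\CC_x(Y)$ of concordance classes of knots in $x$. Likewise $\dot d$ is a metric on the set $\widetilde\CC_x(Y)$ of \emph{almost-concordance} classes of Celoria \cite{ce}. Of the four distances, $d^{\sm}$ is the largest and $\dot d^{\tp}$ is the smallest.

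The concordance light bulb theorem says that $\CC_x(S^1\times S^2)$ is a point when $x$ is a generator. It was proved topologically in \cite{fnop}, and smoothly by Yildiz \cite{y} and in \cite{dnpr}. It holds in any $Y$ as soon as some knot in $x$ meets an embedded sphere in a single point. In the other direction, $\widetilde\CC_x(Y)$ is infinite when $x$ is trivial and $Y\ne S^3$ \cite{y,fnop}, and when $Y$ is a lens space \cite{nopp}. Further cases, and a survey, are given by Stees \cite{st}.

Counting classes does not tell how far apart they are. For instance, the infinite family in \cite[Example 1]{y} consists of knots of genus one. We decide for every pair $(Y,x)$ whether these metric spaces are bounded. Define the \emph{spherical winding number}
$$w(x)=\gcd\{\,S\cdot x\mid S\in\pi_2(Y)\,\},$$
where $S\cdot x\in\Z$ is the ordinary homological intersection number, and $w(x)=0$ if all these numbers vanish.

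\begin{Thm}\label{main1}
Let $x$ be a free homotopy class in $Y\neq S^3$.
\begin{enumerate}
\item If $w(x)\neq1$, then for every knot $K$ in $x$ there are knots $K_1,K_2,\dots$ in $x$ and constants $c>0$ and $C$ such that $\dot d^{\tp}(K_n,K)\geq cn-C$.
\item If $w(x)=1$, then some embedded sphere $S$ has $S\cdot x=1$. If a knot in $x$ meets such a sphere transversely in $2m+1$ points, then $d^{\sm}(K,K')\leq m$ for all knots $K,K'$ in $x$.
\end{enumerate}
Thus each of the four metrics is bounded if and only if $w(x)=1$.
\end{Thm}

Part (1) applies to every class in every irreducible $Y\neq S^3$. In particular it gives, whenever $w(x)\ne1$, the infinitely many almost-concordance classes conjectured in \cite{ce,fnop}. The case $m=0$ of part (2) is the light bulb theorem. For $m>0$ it says, for example, that tying in a local knot of arbitrarily large signature moves $K$ a distance at most $m$. The bound is sharp for every $m$, so there is a whole range of behavior between a single point and infinite diameter.

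\begin{Thm}\label{main2}
Let $m\geq1$ and $Y=\#_{m+1}S^1\times S^2$, and let $s,a_1,\dots,a_m$ be the standard generators of $\pi$. In the class
$$x=s\,[s,a_1]\,[s,a_2]\cdots[s,a_m]$$
each of the four metrics has diameter exactly $m$.
\end{Thm}

Friedl, Nagel, Orson and Powell \cite{fnop} also asked when the concordance group of $S^3$ acts freely on $\CC_x(Y)$ by local knotting. Dual spheres are not the only obstruction. Recall that $J\subset S^3$ is \emph{strongly negative amphichiral} if, after an isotopy, the map $\tau=\operatorname{diag}(1,-1,-1,-1)$ preserves $J$ and reverses its orientation. The figure-eight knot is an example which is not slice.

\begin{Thm}\label{main3}
If $K\subset Y$ meets an embedded projective plane transversely in one point, then $K\#J$ is smoothly concordant to $K$ for every strongly negative amphichiral knot $J$. In particular the action is not free for $\RP^1\subset\RP^3$, although $\pi_2(\RP^3)=0$.
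\end{Thm}

We do not compute the diameter for a general class with $w(x)=1$, and we do not classify the pairs $(Y,x)$ for which the action is free.

Our upper bound uses Norman's trick \cite{no}. Genus bounds from signatures of finite covers go back to Casson and Gordon \cite{cg} and Gilmer \cite{gi}, and Cha \cite{ch1} obtained such bounds from $L^2$-signatures. Signatures of covering links were used for almost-concordance in lens spaces in \cite{nopp}, and Celoria \cite{ce} studied a PL genus by Floer-theoretic methods. The difficulty in our setting is that a surface of positive genus may carry all of $\pi$, so its lifts to a cover need not be separate. We handle this with branched covers that come from finite extensions of quotients of $\pi$. Theorem~\ref{main3} adapts the quotient construction by which strongly negative amphichiral knots are shown to be rationally slice \cite{ka,le}.

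\section{Signatures of Branched Covers, a Genus Bound, and Proof of Theorem \ref{main1}(1)}

In this section surfaces are locally flat, so they have normal bundles \cite[Section 9.3]{fq}. Covers are allowed to be disconnected.

Let $M$ be a closed oriented $3$-manifold with a regular cover having finite deck group $R$. We write $\rho(M)$ for its signature defect invariant, which is the Cheeger--Gromov invariant for the finite group $R$. We need the following properties, for which we refer to \cite{ch2}.
\begin{itemize}
\item[(R1)] If $V$ is a compact oriented topological $4$-manifold with $\partial V=M_1\sqcup-M_0$, and $V'\to V$ is an $R$-cover extending the given ones, then
$$\rho(M_1)-\rho(M_0)=\sigma(V')/|R|-\sigma(V).$$
\item[(R2)] Connected sum with a manifold carrying the trivial cover does not change $\rho$.
\item[(R3)] If $M$ has a triangulation with $t$ tetrahedra, then $|\rho(M)|\leq363090\,t$.
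\end{itemize}

Fix a prime $p$ and a homomorphism $\alpha\colon\pi\to R$ to a finite group. Let $X$ be the exterior of a knot in $Y$, or of a cobordism in $Y\times I$. We call a homomorphism $\psi\colon\pi_1(X)\to P$ to a finite group \emph{admissible} if it sends a meridian to an element of order $p$ lying in a normal $p$-subgroup $A\subset P$. The kernel of $\pi_1(X)\to\pi$ is normally generated by a meridian, so the induced map to $Q=P/A$ factors through $\pi$.

For a knot $K$ and an admissible $\psi$, let $M(K,\psi)\to Y$ be the $P$-cover branched along $K$. Give $M(K,\psi)$ the unbranched $R$-cover pulled back from $Y$ by $\alpha$, and set
$$\rho(K,\psi)=\rho\bigl(M(K,\psi)\bigr)/|P|.$$

\begin{Lem}\label{local}
There is a constant $C_K$ such that $|\rho(K\#J,\psi)|\leq C_K$ for all $J\subset S^3$ and all admissible $\psi$. More precisely, $\psi$ factors through an admissible homomorphism $\bar\psi$ on $\pi_1(Y-K)$, and $\rho(K\#J,\psi)=\rho(K,\bar\psi)$.
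\end{Lem}

\begin{proof}
The group of $J$ is generated by meridians, so its image lies in the nilpotent group $A$. A nilpotent quotient of a classical knot group is cyclic, so $\psi$ factors as claimed. The manifold $M(K\#J,\psi)$ is the connected sum of $M(K,\bar\psi)$ with copies of the $p$-fold branched cover of $J$. These copies lie over a ball in $Y$, so their $R$-covers are trivial and (R2) applies.

Triangulate $Y$ with $t$ tetrahedra so that $K$ is a full subcomplex. This lifts to a triangulation of $M(K,\bar\psi)$ with $|P|t$ tetrahedra. By (R3) we may take $C_K=363090\,t$.
\end{proof}

\begin{Lem}\label{bound}
Let $b$ be the Heegaard genus of $Y$, and let $\Sigma$ be a cobordism of genus $h$ from $K$ to $K'$. If an admissible homomorphism on its exterior restricts to $\psi$ and $\psi'$ at the two ends, then
$$|\rho(K,\psi)-\rho(K',\psi')|\leq2(b+2h+2).$$
\end{Lem}

\begin{proof}
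Let $X$ be the exterior of $\Sigma$, and let $V$ be the $P$-cover of $Y\times I$ branched along $\Sigma$. A subscript $P$ or $Q$ will denote the corresponding unbranched cover. All Betti numbers are taken over $\F_p$.

By the Thom isomorphism there is an exact sequence
$$H_1(\Sigma_Q)\to H_2(X_Q)\to H_2(Y_Q\times I).$$
Now $Y$ has a cell structure with $b$ two-cells, and $\Sigma$ is homotopy equivalent to a wedge of $2h+1$ circles. Hence $b_2(X_Q)\leq|Q|(b+2h+1)$.

Since $A$ is a $p$-group, $\F_p[A]$ has a filtration with $|A|$ trivial one-dimensional quotients. Thus $b_2(X_P)\leq|A|\,b_2(X_Q)$. Filling in the branch set raises $b_2$ by at most its number of components, which is at most $|P|$. Therefore
$$|\sigma(V)|\leq b_2(V)\leq|P|(b+2h+2).$$

The $R$-cover $V'$ of $V$ is the branched cover associated with the product homomorphism to $P\times R$. This homomorphism is again admissible, since $\alpha$ kills meridians. So $|\sigma(V')|\leq|P||R|(b+2h+2)$, and the lemma follows from (R1).
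\end{proof}

Next we construct knots on which $\rho$ is large. The construction is the classical realization of a Hermitian form by surgery on an unlink, as in \cite{lj}.

\begin{Lem}\label{knots}
Let $K\subset Y$ be a knot, and let $\gamma\in G=\pi_1(Y-K)$ satisfy $\alpha(\gamma)\neq1$. There are knots $K_n$ freely homotopic to $K$ and a number $\delta>0$ with the following property. Every admissible $\psi\colon G\to P$ with $\psi(\gamma)=1$ determines an admissible $\psi_n\colon\pi_1(Y-K_n)\to P$ such that
$$\rho(K_n,\psi_n)=\rho(K,\psi)-n\delta.$$
It induces the same map $\pi\to Q$ as $\psi$, and has the same value on a meridian.
\end{Lem}

\begin{proof}
Let $\mu\in G$ be a meridian and let $\ell>1$ be the order of $\alpha(\gamma)$. For roots of unity $\omega,\zeta\ne1$ we have
$$\operatorname{Re}\bigl((1-\omega)(1-\zeta)\bigr)+\operatorname{Re}\bigl((1-\omega)(1-\bar\zeta)\bigr)=2\operatorname{Re}(1-\omega)\operatorname{Re}(1-\zeta)>0.$$
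So we can choose an integer $N>0$ for which at least one of the numbers
$$\lambda(\omega,\zeta)=1-2N\operatorname{Re}\bigl((1-\omega)(1-\zeta)\bigr),\qquad\omega^p=\zeta^\ell=1,$$
is negative. Define $\delta>0$ by letting $1-\delta$ be the average of their signs. Put
$$u=(1-\mu)(1-\gamma),\qquad\lambda=1-N(u+\bar u)\in\Z[G],$$
where the bar inverts group elements.

\smallskip
\noindent\textbf{The knots.} Start with a small unlink $c_1,\dots,c_n$ away from $K$. We modify a component $c_i$ by the following move. Push two fingers of $c_i$ into a ball containing a strand of $K$, and insert the Borromean pure braid on these three strands. If $K$ is erased, the braid becomes trivial, so the $c_i$ still form an unlink in $Y$.

In $Y-K$ the move is undone by two self-crossing changes of $c_i$. They have opposite signs, and their double point loops are $\eta$ and $\mu\eta$, where $\eta\in G$ can be prescribed by choosing the fingers. Thus the move contributes either of $\pm(1-\mu)\eta$ to Wall's self-intersection number of the resulting null-homotopy. Apply it $N$ times with $\eta=1$ and $N$ times with $\eta=\gamma$ to each component, choosing signs so that the total is $-Nu$. The null-homotopies trace out pairwise disjoint immersed disks in $(Y-K)\times I$.

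Attach $2$-handles to $Y\times I$ along the curves $c_i\times\{1\}$ with framing $+1$, and call the result $Z$. Blowing down identifies the top boundary of $Z$ with $Y$. It takes $K\times\{1\}$ to a knot $K_n$ obtained from $K$ by twists inside a ball, so $K_n$ is freely homotopic to $K$. Since the $c_i$ are null-homotopic in $Y-K$, we have $\pi_1(Z-K\times I)=G$. Restricting $\psi$ to the top boundary defines $\psi_n$.

\smallskip
\noindent\textbf{The signatures.} The immersed disks and the cores of the handles form $n$ disjoint spheres in $Z-K\times I$. Each has equivariant intersection number $\lambda$ with itself. Let $V$ be the $P$-cover of $Z$ branched along $K\times I$. It is obtained from $M(K,\psi)\times I$ by attaching $2$-handles along null-homotopic curves. Modulo classes from the boundary, its real intersection form is therefore $n$ copies of multiplication by $\psi(\lambda)$ on $\R[P]$. As $\psi(\gamma)=1$, we get $\psi(\lambda)=1$ and $\sigma(V)=n|P|$.

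For the $R$-cover $V'$ we use $\R[P\times R]$ instead. The images of $\mu$ and $\gamma$ are $(\psi(\mu),1)$ and $(1,\alpha(\gamma))$. They generate a subgroup $\Z/p\times\Z/\ell$, over whose group ring $\R[P\times R]$ is free. So the eigenvalues are the numbers $\lambda(\omega,\zeta)$, all with the same multiplicity, and
$$\sigma(V')=n|P||R|(1-\delta).$$
The formula follows from (R1).
\end{proof}

It remains to find admissible homomorphisms which extend over cobordisms. Let
$$1\to A\to P\to Q\to1$$
be an extension of finite groups with $A$ an elementary abelian $p$-group, classified by $\epsilon\in H^2(Q;A)$. A homomorphism $\phi\colon\pi\to Q$ makes $A$ a local system on $Y$. If $a\in A$ is fixed by $\pi_1(K)$, we write $[K]\otimes a\in H_1(Y;A)$ for the class of $K$ with coefficient $a$.

\begin{Lem}\label{lift}
Suppose that $a\in A$ is fixed by $\pi_1(K)$.
\begin{enumerate}
\item There is a lift $\psi\colon\pi_1(Y-K)\to P$ of $\phi$ sending the meridian to $a$ if and only if $[K]\otimes a$ is Poincar\'e dual to $\phi^*\epsilon$.
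\item If $\Sigma$ is a cobordism from $K$ to another knot, and $a$ is fixed by $\pi_1(\Sigma)$, then every such lift extends over the exterior of $\Sigma$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $(W,B)$ be $(Y,K)$ or $(Y\times I,\Sigma)$. Represent $\phi^*\epsilon$ by a cocycle on $W$. A lift of $\phi$ over $W-B$ amounts to a cochain on $W-B$ whose coboundary is this cocycle. It therefore determines a preimage of $\phi^*\epsilon$ under the map
$$A^{\pi_1(B)}\cong H^2(W,W-B;A)\longrightarrow H^2(W;A),$$
and every preimage arises in this way. Here the first identification is the Thom isomorphism. With the appropriate sign convention for $\epsilon$, the element of $A^{\pi_1(B)}$ so obtained is the value of the lift on the meridian. This proves (1).

For (2), restriction to $Y\times\{0\}$ is an isomorphism on $H^2(-;A)$, and it corresponds to the inclusion $A^{\pi_1(\Sigma)}\subset A^{\pi_1(K)}$. Hence there is a lift $\Psi$ over the exterior of $\Sigma$ sending the meridian to $a$. On $\pi_1(Y-K)$, the lifts $\psi$ and $\Psi$ differ by a crossed homomorphism to $A$ which vanishes on the meridian. This crossed homomorphism factors through $\pi$, so it is defined on the exterior of $\Sigma$ as well. Multiplying $\Psi$ by it gives the required extension.
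\end{proof}

Both of our lower bounds come from the next statement. Its constants do not depend on the extension or on $\phi$.

\begin{Prop}\label{key}
Fix $p,\alpha,K,\gamma$, and let $K_n$ and $\delta$ be as in Lemma~\ref{knots}. Let $\Sigma$ be a cobordism of genus $h$ from $K_n\#J$ to $K\#J'$. Suppose that there are an extension and a homomorphism $\phi$ as above, and a lift $\psi\colon\pi_1(Y-K)\to P$ of $\phi$, such that
\begin{enumerate}
\item $\psi(\mu)\neq1$ and $\psi(\gamma)=1$;
\item $\pi_1(\Sigma)$ acts trivially on $A$.
\end{enumerate}
Then $n\delta\leq2C_K+2(b+2h+2)$.
\end{Prop}

\begin{proof}
The homomorphism $\psi$ is admissible. Compose $\psi_n$ with the natural surjection $\pi_1(Y-K_n\#J)\to\pi_1(Y-K_n)$, and extend the result over the exterior of $\Sigma$ by Lemma~\ref{lift}. By Lemmas~\ref{local} and~\ref{knots}, the invariant at the first end is $\rho(K,\psi)-n\delta\leq C_K-n\delta$. At the other end it is at least $-C_K$. Now apply Lemma~\ref{bound}.
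\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}(1)]
By the Poincar\'e conjecture, $\pi\ne1$. We use two further consequences of geometrization and the work of Agol and Wise; see \cite{afw}. The group $\pi$ is residually finite, and it is good in the sense of Serre. In particular, every class in $H^2(\pi;\F_p)$ is pulled back from a finite quotient of $\pi$.

Suppose first that $\pi$ is infinite. As $w(x)\neq1$, there is a prime $p$ dividing $w(x)$. The Poincar\'e dual of $[K]$ in $H^2(Y;\F_p)$ vanishes on spheres, so by Hopf's exact sequence it comes from $H^2(\pi;\F_p)$. Hence it equals $\phi^*\epsilon$ for a finite quotient $\phi\colon\pi\to Q$ and a class $\epsilon\in H^2(Q;\F_p)$. Let $P$ be the corresponding central extension of $Q$ by $A=\F_p$. Lemma~\ref{lift} provides a lift $\psi$ which sends $\mu$ to a generator of $A$.

The image of $\ker\psi$ in $\pi$ has finite index, so some $\gamma\in\ker\psi$ is nontrivial in $\pi$. Choose a finite quotient $\alpha$ of $\pi$ in which $\gamma$ survives.

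If $\pi$ is finite, choose $p$ not dividing its order. Then $H^2(Y;\F_p)=0$, and Lemma~\ref{lift} with $Q=1$ gives $\psi\colon\pi_1(Y-K)\to\F_p$ sending $\mu$ to a generator. Take any element which is nontrivial in $\pi$, and multiply it by a power of $\mu$ to obtain $\gamma\in\ker\psi$. Let $\alpha$ be the identity of $\pi$.

In both cases $A$ is central, so Proposition~\ref{key} applies to every cobordism from $K_n\#J$ to $K\#J'$. It gives
$$\dot d^{\tp}(K_n,K)\geq\frac{\delta}{4}\,n-\frac{C_K+b+2}{2}.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{main1}(2)}

Write $Y=Y'\#Y''$, where $Y''=\#_kS^1\times S^2$ and every sphere in $Y'$ separates. As a $\Z[\pi]$-module, $\pi_2(Y)$ is generated by the spheres of a prime decomposition together with the $k$ spheres $pt\times S^2$. So the spherical classes in $H_2(Y)$ form the subgroup $H_2(Y'')\cong\Z^k$.

If $w(x)=1$, some class in this subgroup has intersection number one with $x$, and such a class is primitive. Handle slides and reflections realize every automorphism of $H_2(Y'')$ by a diffeomorphism. Hence the class is represented by an embedded sphere in $Y''$, which we may take to miss the connected sum ball.

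Now let $S$ be any embedded sphere with $S\cdot x=1$, and let $K_0$ be a knot in $x$ meeting it transversely in $2m+1$ points. Given $K$ and $K'$ in $x$, choose a generically immersed annulus in $Y\times I$ from $K$ to $K'$ which agrees with $K_0\times I$ near the level $1/2$. It meets the sphere $S'=S\times\{1/2\}$ in $m+1$ points of one sign and $m$ of the other.

Join $m$ pairs of points of opposite sign by disjoint arcs in $S'$ which miss the remaining point. Tube the annulus to itself along these arcs, using the normal circle bundle of $S'$. We obtain a connected, oriented, immersed surface $\Sigma$ of genus $m$ which meets $S'$ in a single point $q$.

The sphere $S'$ has trivial normal bundle, so Norman's trick \cite{no} removes the double points of $\Sigma$, as follows. For each double point take a nearby parallel copy of $S'$. These copies are disjoint, and each meets $\Sigma$ in one point near $q$. Join each double point to the intersection point of its copy by an arc in $\Sigma$. Choose the arcs to be disjoint, to miss the other double points, and to leave the double points along one of the two sheets. Tube the other sheet to the copy of $S'$ along the arc.

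Each step removes a double point, creates no new one, and changes the abstract surface by connected sum with a sphere. The result is a smooth cobordism of genus $m$ from $K$ to $K'$. \qed

\section{Exact Diameters}

\begin{proof}[Proof of Theorem \ref{main2}]
The letter $s$ occurs $2m+1$ times in $x$, with exponent sum one. So a knot $K$ in $x$ meets the sphere dual to $s$ in $2m+1$ points, and Theorem~\ref{main1}(2) gives $d^{\sm}\leq m$. It suffices to find a knot at $\dot d^{\tp}$-distance at least $m$ from $K$.

Fix a prime $p>m+1$. Since $\pi$ is a nonabelian free group, there is an element $\gamma$ of the second derived subgroup of $\pi_1(Y-K)$ which is nontrivial in $\pi$. Choose a finite quotient $\alpha$ of $\pi$ in which $\gamma$ survives. Form the knots $K_n$ of Lemma~\ref{knots}, and fix $n$ with
$$n\delta>2C_K+2(b+2m).$$
Suppose that $\Sigma$ is a cobordism of genus $h<m$ from $K_n\#J$ to $K\#J'$.

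Project $\Sigma$ to $Y$ and close it up with a homotopy between its boundary components. This gives a map to $Y$ from a closed oriented surface of genus $h+1$. Cup products of one-dimensional classes vanish in $Y$, so the image of $H^1(Y;\mathbb Q)$ in the cohomology of this surface is isotropic. Its dimension is thus at most $h+1<m+1$. Consequently there is a nonzero homomorphism $\theta\colon\pi\to\Z$ vanishing on the image of $\pi_1(\Sigma)$. In particular $\theta(s)=\theta(x)=0$.

Under $g\mapsto t^{\theta(g)}$, the Fox derivatives $\partial x/\partial a_i$ map to zero, and $\partial x/\partial s$ maps to
$$f(t)=m+1-\sum_{i=1}^m t^{\theta(a_i)}.$$
Not all the $\theta(a_i)$ vanish. So the constant coefficient of $f$ lies between $2$ and $m+1$, and some other coefficient lies between $-m$ and $-1$. Since $p>m+1$, the reduction of $f$ modulo $p$ has at least two terms. It therefore has a nonzero root $t_0$ in a finite field $A$ of characteristic $p$.

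Let $Q=\langle t_0\rangle\subset A^\times$, let $\phi(g)=t_0^{\theta(g)}$, and let $P=A\rtimes Q$, so that $\epsilon=0$. The cellular $1$-cycle representing $[K]\otimes1\in H_1(Y;A)$ is the vector of Fox derivatives of $x$ evaluated by $\phi$, and this vector is zero. By Lemma~\ref{lift} there is a lift $\psi\colon\pi_1(Y-K)\to P$ with $\psi(\mu)\ne1$.

The group $P$ is metabelian, so $\psi(\gamma)=1$. By the choice of $\theta$, the group $\pi_1(\Sigma)$ acts trivially on $A$. Proposition~\ref{key} now gives $n\delta\leq2C_K+2(b+2m)$, a contradiction.
\end{proof}

\section{Projective Planes}

\begin{proof}[Proof of Theorem \ref{main3}]
We begin with $\RP^1\subset\RP^3$. Regard $S^3\times[-1,1]$ as $S^4$ with two polar caps removed. The involution $(z,t)\mapsto(\tau z,-t)$ extends to the linear involution $\operatorname{diag}(1,-1,-1,-1,-1)$ of $S^4$, which interchanges the caps. It preserves the annulus $J\times[-1,1]$ together with its orientation. Both of its fixed points lie on this annulus, since $\tau$ acts on the circle $J$ as a reflection.

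Delete small invariant balls about the two fixed points and take the quotient. The ambient space becomes $\RP^3\times I$ with an open $4$-ball removed. The annulus becomes a smooth oriented pair of pants. One of its boundary components is a copy of $J$ in the boundary of the ball. The other two are projective lines, one in each end of $\RP^3\times I$, because the annulus is equivariantly linear near the fixed points.

Remove a neighborhood of an arc in the pair of pants from the copy of $J$ to the lower end. The ambient space is now $\RP^3\times I$, and the surface is a concordance from $\RP^1\#J_1$ to $\RP^1$. Here $J_1$ agrees with $J$ up to mirror image and reversal. The orientations of the projective lines do not matter, since a rotation of $\RP^3$ reverses $\RP^1$. Strongly negative amphichiral knots are closed under mirror image and reversal, so by changing the initial knot we can arrange that $J_1=J$.

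For the general case we make this concordance standard near an arc. The annulus carries $\pi_1(\RP^3)$, so it contains a spanning arc homotopic rel endpoints to a vertical arc $pt\times I$. Homotopic arcs in a $4$-manifold are isotopic, so we may assume that the arc is vertical. The direction of the annulus normal to the arc traces a path in $S^2$. As $S^2$ is simply connected, a further isotopy makes the annulus a product near the arc. Removing a product neighborhood leaves a concordance of arcs in $(\RP^3-\operatorname{int}B^3)\times I$ which is a product along the boundary.

Finally, suppose that $K\subset Y$ meets a projective plane transversely in one point. A tubular neighborhood of this plane is $\RP^3-\operatorname{int}B^3$, and $K$ meets it in a fiber, that is, in a punctured projective line. Insert the concordance just constructed over this neighborhood, and use the product concordance elsewhere. This is a smooth concordance from $K\#J$ to $K$.
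\end{proof}

\end{document}
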